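\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,booktabs}

\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PDelta}{\mathrm{P}\Delta}
\newcommand{\alt}{\mathrm{Alt}}
\newcommand{\symm}{\mathrm{Sym}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Classes of maximal subgroups of classical groups]{The optimal bound for the number of conjugacy classes of maximal subgroups of finite classical groups}
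\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an almost simple group with classical socle of dimension $n$ over a field of size $p^f$. We prove that $G$ has at most $\frac14n^{5/3}+O(n^{3/2+\eps})+\omega(f)$ conjugacy classes of core-free maximal subgroups, where $\omega(f)$ is the number of prime divisors of $f$. The exponent $5/3$, the constant $\frac14$ and the term $\omega(f)$ are best possible. For symplectic and orthogonal groups the bound is $O(n)+\omega(f)$. Thus the linear growth in the rank suggested by Guralnick, Larsen and Tiep holds for these groups, and fails for linear and unitary groups. The main tool is a lower bound for the dimensions of restricted irreducible modules, valid in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite almost simple group whose socle is of Lie type, of rank $l$ over $\F_q$. Write $m(G)$ for the number of conjugacy classes of maximal subgroups of $G$ that do not contain the socle. When the socle is classical, estimating $m(G)$ is mostly a matter of counting irreducible representations of quasisimple groups. In this way R.~Guralnick, M.~Larsen and P.~H.~Tiep \cite{GLT} proved that
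\[
m(G)<al^6+bl\log\log q
\]
for some constants $a$ and $b$, and they suggested that $l^6$ could be replaced by $l$. For a classical socle of dimension $n$, J.~H\"as\"a \cite{Hasa} obtained
\begin{equation}\label{eq:hasa}
m(G)<2n^{5.2}+n\log_2\log_2q,
\end{equation}
which is the best previous bound known to us.

Here we determine the true order of growth. Let $\omega(f)$ denote the number of distinct primes dividing $f$.

\begin{thm}\label{thm:main}
Let $G$ be a finite almost simple group whose socle $G_0$ is a classical group of dimension $n$ over $\F_q$, where $q=p^f$ and $p$ is prime.
\begin{itemize}
\item[(a)] If $G_0$ is linear or unitary, then for every $\eps>0$,
\[
m(G)\le\tfrac14\,n^{5/3}+O(n^{3/2+\eps})+\omega(f).
\]
\item[(b)] If $G_0$ is symplectic or orthogonal, then $m(G)\le O(n)+\omega(f)$.
\item[(c)] If $n\ge13$, then in all cases $m(G)<1000\,n^{5/2}+\omega(f)$.
\end{itemize}
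\end{thm}

Implied constants in this paper depend at most on $\eps$, and we have not computed them. Part (c) has a weaker exponent than (a), but it is explicit. Since $\omega(f)\le\log_2\log_2q$, it improves on \eqref{eq:hasa} for every $n\ge13$ and every $q$. For $n\le12$ all the maximal subgroups are listed in \cite{BHR}.

If $G$ is simple and $n\ge13$, the parabolic and subfield subgroups already give $m(G)\ge n/2+\omega(f)-2$. So the term $\omega(f)$ is optimal, and so is the order of magnitude in (b). The next theorem shows that the leading term in (a) is optimal too. We write $\PSL^+=\PSL$ and $\PSL^-=\PSU$.

\begin{thm}\label{thm:sharp}
Let $r\equiv1\pmod3$ be a sufficiently large prime, let $n=r^3+1$ and let $\delta=\pm1$. If $p$ is any prime with
\[
p\equiv-\delta r\pmod{r^2-1}\qquad\text{and}\qquad p\equiv\delta\pmod{r^2-r+1},
\]
then
\[
m\bigl(\PSL^\delta_n(p)\bigr)\ge\tfrac14\,n(r-1)^2\ge\tfrac14\,n^{5/3}-\tfrac12\,n^{4/3}.
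\]
\end{thm}

\begin{remark}
The two moduli are coprime, and by Linnik's theorem we can take $p\le n^{O(1)}$. Hence no bound of the form $al^c+bl\log\log q$ holds with $c<5/3$. In particular, the suggestion in \cite{GLT} is false for linear and unitary groups. On the other hand, Theorem~\ref{thm:main} and \cite[Theorem~1.3]{LMS} give $m(G)=O(l^{5/3}+\log_2\log_2q)$ for all groups of Lie type.
\end{remark}

The upper bounds rest on results about representation growth. For a simple, simply connected algebraic group $\bH$ in characteristic $p$, let $R_n(\bH)$ be the number of restricted irreducible modules of dimension at most $n$. It was shown in \cite{GLT} that $R_n(\bH)\le n^{3.8}$. In characteristic zero the corresponding count is at most $n$, by \cite{GLM}. We obtain a linear bound in every characteristic. The example of $\SL_2$ shows that this is the right order.

\begin{thm}\label{thm:restricted}
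For all $\bH$, $p$ and $n$ we have $R_n(\bH)\le101\,n$.
\end{thm}

In cross characteristic, H\"as\"a's bound for the number of representations of degree $n$ is linear in $n$, and the groups $\SL_2(Q)$ attain this order. All other groups contribute much less.

\begin{thm}\label{thm:cross}
Let $p$ be a prime and $n>1$. Consider the irreducible representations of degree $n$ in characteristic $p$ of the universal covers of all simple groups of Lie type of characteristic different from $p$.
\begin{itemize}
\item[(a)] The groups other than $\PSL_2(Q)$ and $\PSL^\pm_3(Q)$ together have $O(n^{1/2+\eps})$ such representations.
\item[(b)] Up to automorphisms, the total number of such representations that are not self-dual is at most $\frac14n^{2/3}+O(n^{1/2+\eps})$.
\end{itemize}
\end{thm}

Section~\ref{sec:prelim} collects the published results that we use. Theorem~\ref{thm:restricted} is proved in Section~\ref{sec:defining}, and Theorem~\ref{thm:cross} in Section~\ref{sec:cross}. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:main} and prove Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}. The last two sections depend on the classification of finite simple groups.

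\section{Preliminaries}\label{sec:prelim}

Modules are taken over $k=\overline{\F}_p$. We write $A\ll B$ for $A=O(B)$, and we use freely that $n$ has $O(n^\eps)$ divisors.

\subsection*{Algebraic groups}
Let $\bH$ be simple and simply connected over $k$. Its root system $\Phi$ has rank $l$ and $N$ positive roots. The simple roots $\alpha_i$, simple reflections $s_i$ and fundamental weights $\varpi_i$ are numbered as in Bourbaki. A weight $\lambda=\sum a_i\varpi_i$ is \emph{restricted} if $0\le a_i<p$ for all $i$. We then put
\[
x_i=a_i+1.
\]

Premet's theorem \cite{Premet} says that for restricted $\lambda$ the irreducible module $L(\lambda)$ has the same set of weights as in characteristic zero, provided that $p\ne2$ if there are two root lengths and $p\ne3$ in type $G_2$. In type $A_l$ it follows that $\lambda-\sum t_i\alpha_i$ is a weight whenever $a_1\ge t_1\ge\dots\ge t_l\ge0$. Hence
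\begin{equation}\label{eq:binom}
\dim L(\lambda)\ge\binom{a_1+l}{l}\ge\frac{x_1^l}{l!}\qquad\text{in type }A_l,
\end{equation}
and the same holds with $a_l$ in place of $a_1$.

For classical $\Phi$, call $\lambda$ \emph{natural} if $\lambda=\varpi_1$, or if $\Phi=A_l$ and $\lambda=\varpi_l$. Every other nonzero restricted weight satisfies
\begin{equation}\label{eq:quad}
\dim L(\lambda)\ge l^2/2.
\end{equation}
To see this, count the Weyl orbit of $\lambda$. If $\lambda$ is a proper multiple of a natural weight $\varpi_i$, count the orbit of $\lambda-\alpha_i$ instead.

We need the translation principle in the following form \cite[II.7.11, II.7.15]{Jantzen}. Let $\lambda$ be a dominant weight in a facet $\mathcal F$ for the dot action of the affine Weyl group $W_p$. Write $\ch L(\lambda)=\sum_{w\in W_p}b_w\chi(w\cdot\lambda)$, a finite sum of Weyl characters. For any weight $\mu$ in the closure of $\mathcal F$,
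\begin{equation}\label{eq:transl}
\sum_wb_w\chi(w\cdot\mu)=
\begin{cases}
\ch L(\mu)&\text{if $\mu$ lies in the upper closure of $\mathcal F$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}

\subsection*{Cross characteristic}
Let $H$ be a finite simply connected group of Lie type of rank $l$ over $\F_Q$, where $Q$ is a power of a prime $r\ne p$. Brauer characters are taken with respect to $p$.
\begin{itemize}
\item[(C1)] Up to automorphisms, the representations considered in Theorem~\ref{thm:cross} number fewer than $15n$, if $\alt(5)$ and $\alt(6)$ are left out \cite[Corollary~1.5]{Hasa}.
\item[(C2)] Nontrivial irreducible Brauer characters of $H$ have degree $\gg Q^2$, unless $H$ has type $A_1$ or ${}^2\!B_2$ or is one of finitely many small groups \cite{LaSe}.
\item[(C3)] Let $H$ be classical with $l\ge6$. Then $H$ has $O(Q^l)$ conjugacy classes \cite{FG}. Its nontrivial irreducible Brauer characters have degree $\gg Q^l$, and all but at most $Q+1$ of them have degree $\gg Q^{2l-3}$. These gap results are tabulated, with their sources, in \cite[Section~3]{Hasa}.
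\end{itemize}

Suppose that $H=\bH^F$ for a Frobenius endomorphism $F$, where now $\bH$ has characteristic $r$. Let $H^*=\bH^{*F}$ be the dual group, and let $\cE(H,s)$ be the rational Lusztig series of a semisimple element $s\in H^*$. The following facts can be found in \cite[Chapters~8, 9 and~15]{CE}.
\begin{itemize}
\item[(L1)] The size of $\cE(H,s)$ is bounded in terms of $l$. The degrees of its members are divisible by $|H^*:C_{H^*}(s)|_{r'}$.
\item[(L2)] If $C_{\bH^*}(s)$ lies in an $F$-stable Levi subgroup $\bL^*$, then Lusztig induction $\pm R_\bL^\bH$ maps $\cE(\bL^F,s)$ bijectively onto $\cE(H,s)$. Each $z\in Z(\bL^*)^F$ defines a linear character $\hat z$ of $\bL^F$, of order dividing that of $z$, such that $\cE(\bL^F,sz)=\hat z\,\cE(\bL^F,s)$.
\item[(L3)] (Brou\'e--Michel.) For a $p'$-element $s$, let $\cE_p(H,s)$ be the union of the series $\cE(H,st)$ over the $p$-elements $t\in C_{H^*}(s)$. Then $\cE_p(H,s)$ is a union of $p$-blocks.
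\end{itemize}

\subsection*{Alternating groups}
Let $D^\mu$ be the irreducible $k\symm(d)$-module labelled by a $p$-regular partition $\mu$. After tensoring with the sign module if necessary, we may assume that $\mu_1$ is at least the first part of the label of $D^\mu\otimes\mathrm{sgn}$.
\begin{itemize}
\item[(A1)] If $d\ge5$, then $\dim D^\mu\ge2^{(d-\mu_1)/2}$ \cite[Theorem~5.1]{GLT}.
\item[(A2)] If $d\ge15$ and $\mu_1\le d-2$, then $\dim D^\mu\ge d(d-5)/2$ \cite[Theorem~7 and Appendix]{James}. The module $D^{(d-1,1)}$ is self-dual, has dimension $d-1$ or $d-2$, and is irreducible over $\alt(d)$.
\item[(A3)] If $d\ge8$, then faithful irreducible modules for the double cover of $\alt(d)$ have dimension at least $2^{(d-4)/2}$ \cite[Theorem~A]{KT}.
\end{itemize}

\section{Defining characteristic}\label{sec:defining}

In this section $\lambda$ is always restricted. The bounds of \cite{GLT} come from counting distinct weights, which ignores multiplicities. We realise $L(\lambda)^*$ by polynomial functions on an abelian unipotent subgroup, and then use the familiar device of counting leading monomials of partial derivatives.

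\begin{lemma}\label{lem:word}
Let $i_1,\dots,i_m\in\{1,\dots,l\}$, and put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. Assume that no sum of two of the $\beta_j$ lies in $\Phi\cup\{0\}$. Then
\[
\dim L(\lambda)\ge x_{i_1}x_{i_2}\cdots x_{i_m}.
\]
\end{lemma}

\begin{proof}
Let $v$ be a highest weight vector. Let $u_i(t)$ be the root elements for $\alpha_i$, and let $n_i$ be the usual representative of $s_i$. For $t=(t_1,\dots,t_m)\in k^m$ put
\[
P(t)=u_{i_1}(t_1)n_{i_1}\cdots u_{i_m}(t_m)n_{i_m}v.
\]
Moving the $n_i$ to the right gives $P(t)=u(t)\,n_{i_1}\cdots n_{i_m}v$, where $u(t)$ is a product of root elements for $\beta_1,\dots,\beta_m$ with parameters $\pm t_j$. These root subgroups commute by hypothesis. Therefore $P(t+t')=u(t')P(t)$.

It follows that the space of polynomials $E=\{\eta\circ P:\eta\in L(\lambda)^*\}$ is invariant under translations, and hence under partial differentiation. Clearly $\dim E\le\dim L(\lambda)$.

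In the standard notation for divided powers, $n_iv=\pm f_i^{(a_i)}v$ and $e_i^{(a_i)}f_i^{(a_i)}v=v$. So $u_i(t)n_iv$ is a polynomial in $t$ of degree $a_i$ with top coefficient $\pm v$. Order monomials lexicographically with $t_m>\dots>t_1$. Working from the right, we find that $P(t)$ has leading term $\pm t^bv$, where $b=(a_{i_1},\dots,a_{i_m})$. Choose $\eta$ with $\eta(v)=1$. Then $g=\eta\circ P\in E$ has leading monomial $t^b$.

All entries of $b$ are less than $p$. Hence, if $0\le c_j\le b_j$ for all $j$, the derivative $\partial^cg$ has leading monomial $t^{b-c}$. These $\prod_j(b_j+1)$ elements of $E$ are linearly independent.
\end{proof}

\begin{table}[hbt]
\[
\begin{array}{llc}
\toprule
\Phi&\text{exponents }c_i&C_\Phi\\
\midrule
A_l&\min(i,\,l+1-i)&33\\
B_l\ (l\ge3)&1+\frac12\min(i,\,l-i)&101\\
C_l\ (l\ge2)&i&3\\
D_l\ (l\ge4)&1,2,\dots,l-2,\frac{l-1}2,\frac{l-1}2&12\\
G_2&1,2&2\\
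F_4&\frac32,\frac52,\frac32,1&10\\
E_6&2,2,3,4,3,2&7\\
E_7&2,3,4,6,5,4,3&3\\
E_8&2,3,4,6,5,4,3,1&3\\
\bottomrule
\end{array}
\]
\caption{Exponents and growth constants}\label{tab:exp}
\end{table}

\begin{cor}\label{cor:dim}
With the $c_i$ as in Table~\ref{tab:exp}, we have $\dim L(\lambda)\ge\prod_ix_i^{c_i}$.
\end{cor}

\begin{proof}
Let $\mu$ be a minuscule dominant coweight and put $\mu_0=\mu$. As long as $\mu_{j-1}$ is not antidominant, choose $i_j$ with $\langle\alpha_{i_j},\mu_{j-1}\rangle=1$, and set
\[
\mu_j=s_{i_j}\mu_{j-1}=\mu_{j-1}-\alpha_{i_j}^\vee.
\]
The process ends at $w_0\mu$. Each $\beta_j$ satisfies $\langle\beta_j,\mu\rangle=1$. So Lemma~\ref{lem:word} applies, and the word is reduced because all $\beta_j$ are positive. The number of occurrences of $i$ in the word is the coefficient of $\alpha_i^\vee$ in $\mu-w_0\mu$.

We may also make this construction in a connected subdiagram and then append each unused index once. Indeed, suppose that a reduced word for $w$ does not involve $i$. Appending $i$ keeps the word reduced and adds the root $w\alpha_i$. Now $w^{-1}(\beta_j+w\alpha_i)=w^{-1}\beta_j+\alpha_i$, and $w^{-1}\beta_j$ is a negative root not involving $\alpha_i$. So the sum is not in $\Phi\cup\{0\}$.

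Finally, taking geometric means of two bounds shows that the average of two valid exponent vectors is valid.

For $A_l$ use the middle node, and for $C_l$, $E_6$ and $E_7$ use any minuscule coweight. For $D_l$ average the vectors given by the nodes $l-1$ and $l$. For $B_l$ average the vector $(2,\dots,2,1)$ given by node $1$ with the vector given by the subdiagram $A_{l-1}$. For $F_4$ average the vectors $(2,2,1,1)$ and $(1,3,2,1)$ given by the subdiagrams $B_3$ and $C_3$. For $E_8$ use the subdiagram $E_7$. For $G_2$ apply the lemma to the word $2,1,2$, whose roots are $\alpha_2$, $\alpha_1+\alpha_2$ and $3\alpha_1+2\alpha_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:restricted}]
We show that $R_n(\bH)\le C_\Phi n$, with $C_\Phi$ as in Table~\ref{tab:exp}. If at most one exponent equals $1$, summing over the other variables gives
\[
R_n(\bH)\le n\prod_{c_i>1}\zeta(c_i).
\]
This yields the constants in the table. The largest arises for $B_l$, where the product is at most $\prod_{j\ge1}\zeta(1+j/2)^2<101$.

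There remains $A_l$ with $l\ge2$. Fix $x_2,\dots,x_{l-1}$ and put $y=\prod_{1<i<l}x_i^{c_i}$. Then $x_1x_l\le n/y$, and $x_1,x_l\le\sqrt{2n}$ by \eqref{eq:binom}. The number of such pairs is at most the area of the region they define, which is $(n/y)(1+\ln2y)$. Each exponent $j\ge2$ occurs at most twice, so summation gives
\[
R_n(\bH)\le n\prod_{j\ge2}\zeta(j)^2\cdot\Bigl(1+\ln2-2\sum_{j\ge2}\frac{j\,\zeta'(j)}{\zeta(j)}\Bigr)<5.27\cdot6.09\,n<33n.\qedhere
\]
\end{proof}

For the application we must sum over all ranks. We also need a smaller bound for modules that are not self-dual. The next two lemmas deal with large and with bounded rank respectively.

\begin{lemma}\label{lem:large}
For each $\eps>0$ there is an $l_0$ such that $R_n(\bH)\ll n^\eps$ whenever $l\ge l_0$.
\end{lemma}

\begin{proof}
Fix an integer $J\ge\max(1,2/\eps)$. Put $R=6J^2$ and $l_0=2R$, and let $\dim L(\lambda)\le n$.

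We claim that $x_i\le Rn^{1/R}$ for all $i$. Apart from node $l$ in types $B_l$ and $C_l$, every node is an end node of a subdiagram of type $A_R$. The claim then follows from \eqref{eq:binom} for the corresponding Levi subgroup. In type $C_l$ we have $x_l^l\le n$ by Corollary~\ref{cor:dim}. In type $B_l$ we may assume that $p>2$, since otherwise $x_l\le2$. The short positive roots $\gamma_1,\dots,\gamma_l$ are mutually orthogonal, and $\langle\lambda,\gamma_j^\vee\rangle\ge a_l$. By Premet's theorem, $\lambda-\sum t_j\gamma_j$ is a weight whenever $0\le t_j\le a_l$ for all $j$. So again $x_l^l\le n$.

The $c_i$ lie in $\frac12\mathbb Z$, and no value occurs more than three times. Thus at most $6J$ indices have $c_i\le J$, and the corresponding $x_i$ can be chosen in at most $R^{6J}n^{1/J}$ ways. By Corollary~\ref{cor:dim}, the remaining $x_i$ can be chosen in at most
\[
n^{1/J}\prod_{c_i>J}\zeta(c_i/J)
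\]
ways. The last product is bounded in terms of $J$.
\end{proof}

\begin{lemma}\label{lem:line}
Assume that $\varpi_1$ is minuscule. Given $a_2,\dots,a_l$ and $n\ge1$, there are at most $N^2$ values of $a_1$ for which $\dim L(\lambda)=n$.
\end{lemma}

\begin{proof}
For integers $-1\le a\le p-1$ put $\lambda(a)=a\varpi_1+\sum_{i\ge2}a_i\varpi_i$. Call $a$ \emph{critical} if $p$ divides $\langle\lambda(a)+\rho,\alpha^\vee\rangle$ for some positive root $\alpha$ with $\langle\varpi_1,\alpha^\vee\rangle=1$. Both $-1$ and $p-1$ are critical, and at most $N$ critical values are nonnegative.

Let $b<c$ be consecutive critical values. It suffices to show that there are at most $N$ solutions with $b<a\le c$, and we may assume that $c>b+1$. Since $\varpi_1$ is minuscule, the weights $\lambda(a)$ with $b<a<c$ lie in a single facet. The weight $\lambda(c)$ lies in its upper closure. The weight $\lambda(b)$ lies in its closure but not in its upper closure.

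By \eqref{eq:transl} and Weyl's dimension formula, there is a polynomial $D$ of degree at most $N$ such that $D(a)=\dim L(\lambda(a))$ for $b<a\le c$, and $D(b)=0$. So $D-n$ is a nonzero polynomial, and it has at most $N$ roots.
\end{proof}

By a \emph{Lie type} we mean a symbol such as $A_5$, ${}^2\!A_5$ or ${}^3\!D_4$. Let $\gamma(n)$ be the number of pairs consisting of a Lie type and a restricted weight $\lambda$ of its root system with $\dim L(\lambda)=n$. Let $\gamma^*(n)$ count those pairs for which $L(\lambda)$ is not self-dual.

\begin{lemma}\label{lem:gamma}
For $n\ge2$ we have
\[
\gamma(n)\le320\,n^{3/2},\qquad\gamma(n)\ll n,\qquad\gamma^*(n)\ll n^{1/2+\eps}.
\]
\end{lemma}

\begin{proof}
In the six series $A$, ${}^2\!A$, $B$, $C$, $D$, ${}^2\!D$, natural weights give at most $8$ pairs. By \eqref{eq:quad}, all other weights have $l\le\sqrt{2n}$. The constants $C_\Phi$ add up to $194$ over these six series, and to $59$ over the ten remaining Lie types. Hence
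\[
\gamma(n)\le194\,n\sqrt{2n}+59n+8\le320\,n^{3/2}.
\]

By Lemma~\ref{lem:large}, the ranks $l\ge l_0$ contribute $O(n^{1/2+\eps})$ in total. Together with Theorem~\ref{thm:restricted} this gives $\gamma(n)\ll n$.

For $\gamma^*(n)$ it remains to treat a fixed rank. Modules that are not self-dual occur only for $A_l$ with $l\ge2$, for $D_l$ with $l\ge5$ odd, and for $E_6$. In each case $\varpi_1$ is minuscule. In type $A_l$ we may assume by duality that $a_1\ge a_l$. Corollary~\ref{cor:dim} then gives $(x_2\cdots x_l)^2\le n$ in all three cases. This leaves $O(n^{1/2+\eps})$ choices for $a_2,\dots,a_l$. By Lemma~\ref{lem:line}, each choice allows boundedly many values of $a_1$.
\end{proof}

\section{Cross characteristic}\label{sec:cross}

We count Brauer characters by semisimple classes, as Liebeck and Shalev \cite{LiSh} did for ordinary characters. The divisibility statement in the next lemma was observed by Hiss and Malle \cite{HM}. The other statement is proved by an argument of Geck and Hiss \cite{GH}, which we give in a form that covers every prime $p\ne r$.

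\begin{lemma}\label{lem:series}
Let $s\in H^*$ be a semisimple $p'$-element. The number of irreducible Brauer characters in $\cE_p(H,s)$ is bounded in terms of $l$. Their degrees are divisible by $|H^*:C_{H^*}(s)|_{r'}$.
\end{lemma}

\begin{proof}
Write $\chi^\circ$ for the restriction of $\chi$ to $p$-regular elements. By (L3), the Brauer characters in question form a $\mathbb Z$-basis of the group generated by the $\chi^\circ$ with $\chi\in\cE_p(H,s)$. Since $C_{H^*}(st)\le C_{H^*}(s)$, divisibility follows from (L1).

Each $p$-element $t\in C_{H^*}(s)$ lies in an $F$-stable maximal torus $\bT$ of $C^\circ_{\bH^*}(s)$. There are boundedly many such tori up to conjugacy in $C_{H^*}(s)$, so we may fix $\bT$.

Call two $p$-elements $t,t'\in\bT^F$ equivalent if they have the same centraliser $\mathbf C$ in $\bH^*$ and $t^{-1}t'\in Z(\mathbf C)^\circ$. The group $\mathbf C$ is generated by $\bT$, some root subgroups and some elements of the normaliser of $\bT$. So there are boundedly many possibilities for $\mathbf C$, and $Z(\mathbf C)/Z(\mathbf C)^\circ$ has bounded order. As $t\in Z(\mathbf C)$, the number of equivalence classes is bounded.

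Let $t'=tz$ be equivalent to $t$. The Levi subgroup $\bL^*=C_{\bH^*}(Z(\mathbf C)^\circ)$ is $F$-stable and contains the centralisers of $st$ and $st'$. By (L2), the members of $\cE(H,st)$ and $\cE(H,st')$ are respectively the characters $\pm R_\bL^\bH(\psi)$ and $\pm R_\bL^\bH(\hat z\psi)$, with $\psi\in\cE(\bL^F,st)$. Here $\hat z$ has $p$-power order, so $(\hat z\psi)^\circ=\psi^\circ$. By the character formula for Lusztig induction, $R_\bL^\bH(\psi)^\circ$ depends only on $\psi^\circ$. Hence the two series have the same restrictions. By (L1), there are only boundedly many distinct $\chi^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Any finite set of groups contributes $O(1)$. So we may assume that the universal cover is the simply connected group $H$.

\textbf{Large rank.} Choose $l_0\ge9$ with $(l_0+1)/(2l_0-3)\le\frac12+\frac\eps2$, and let $l\ge l_0$. By (C3), only $O(\log n)$ ranks occur. For each of them the number of characters of degree $n$ is
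\[
\ll\sum_{Q^l\ll n}(Q+1)+\sum_{Q^{2l-3}\ll n}Q^l\ll n^{2/l}+n^{(l+1)/(2l-3)}.
\]
The total is $O(n^{1/2+\eps})$.

\textbf{Suzuki and Ree groups.} Types ${}^2\!B_2$ and ${}^2G_2$ contribute $O(n^{1/2})$ by \cite[Lemma~4.1]{Hasa}. The group ${}^2\!F_4(Q)$ has $O(Q^2)$ classes, and its nontrivial degrees are $\gg Q^{11/2}$ by \cite{LaSe}. As $Q$ is a power of $2$, this type contributes $O(n^{4/11})$.

\textbf{Bounded rank.} Fix one of the remaining Lie types, with $2\le l<l_0$. By (C2) we have $Q\ll n^{1/2}$. So by Lemma~\ref{lem:series}, the sets $\cE_p(H,1)$ contribute $O(n^{1/2})$ as $Q$ varies.

Now let $s\ne1$. Since $\bH^*$ is adjoint, the root system $\Psi$ of $C^\circ_{\bH^*}(s)$ is proper. Suppose that it has rank $l-z$ and $N'$ positive roots. There are boundedly many possibilities for $\Psi$ together with the action of $F$, and we fix one of them.

For each $Q$ there are $O(Q^z)$ classes of such elements $s$. The index $|H^*:C_{H^*}(s)|_{r'}$ is $\gg Q^{N-N'}$, and it is given by one of boundedly many nonconstant rational functions of $Q$. By Lemma~\ref{lem:series} it divides $n$. Hence only $O(n^\eps)$ values of $Q$ occur, and the contribution is
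\begin{equation}\label{eq:contrib}
O\bigl(n^{z/(N-N')+\eps}\bigr).
\end{equation}

We have $z/(N-N')\le l/N$. This inequality is from \cite{LiSh}, and here is a short proof. For $\alpha>0$ let $\pi_\alpha$ be the orthogonal projection onto the line through $\alpha$. The sum of the $\pi_\alpha$ commutes with the Weyl group and has trace $N$, so it is the scalar $N/l$. Compress this identity to the $z$-dimensional space $\Psi^\perp$ and take traces. The roots of $\Psi$ contribute $0$ and the others contribute at most $1$ each. Thus $zN/l\le N-N'$.

Except in types $A_1$ and $A_2$ we have $l/N\le\frac12$. This proves (a).

\textbf{The groups $\SL_2(Q)$.} Every irreducible Brauer character is the restriction of an ordinary one; see the proof of \cite[Theorem~1.2]{Hasa}. The only non-real ones have degree $(Q\pm1)/2$, and there are at most two of each of these degrees. So these groups contribute $O(1)$ to (b).

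\textbf{The groups $\SL^\delta_3(Q)$.} The case $s=1$ was treated above. If $\Psi$ has type $A_1$, then \eqref{eq:contrib} is $O(n^{1/2+\eps})$. If $s$ has disconnected centraliser, then $s^3=1$, and these boundedly many classes contribute $O(n^{1/2})$, just as $s=1$ does.

So let $C_{\bH^*}(s)$ be a torus $\bT$. Then $\cE_p(H,s)$ consists of irreducible Deligne--Lusztig characters, all with the same restriction to $p$-regular elements. This restriction is the unique irreducible Brauer character in $\cE_p(H,s)$. For the three classes of tori, its degree is
\[
(Q+\delta)(Q^2+\delta Q+1),\qquad Q^3-\delta,\qquad(Q-\delta)(Q^2-1).
\]
The relative Weyl group has order $6$, $2$ or $3$ respectively, and it acts freely on the elements $s$ in question. So each class of tori gives at most $\frac12(Q+1)^2$ characters.

For an integer $y\ge3$, the values of these six polynomials in the interval $[y^3-1,(y+1)^3-1)$ are attained at $Q=y$ or $Q=y+1$, and they are
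\[
y^3-1<y^3+1<y^3+y^2-y-1<y^3+y^2+y<y^3+2y^2<y^3+2y^2+2y+1.
\]
Therefore a large $n$ determines $Q$, $\delta$ and the class of $\bT$, and $Q=n^{1/3}+O(1)$.

Finally, these characters are invariant under $\mathrm{GL}^\delta_3(Q)$, in which every element is conjugate to its transpose. So the inverse-transpose automorphism sends each of them to its dual. Those that are not self-dual thus form at most $\frac14(Q+1)^2=\frac14n^{2/3}+O(n^{1/3})$ orbits. This proves (b).
\end{proof}

\section{Main result}\label{sec:main}

Let $G$ and $G_0$ be as in Theorem~\ref{thm:main}, and assume for the moment that $n\ge13$. The natural module $V$ is defined over $\F=\F_{q^u}$, where $u=2$ for unitary groups and $u=1$ otherwise. Put $\bar V=V\otimes k$. Let $\PDelta$ be the projective similarity group and let $\sigma=|\PDelta:G_0|$. Then $\sigma\le n$ always, and $\sigma\le8$ for symplectic and orthogonal groups \cite[Table~2.1.D]{KL}.

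Let $M$ be a maximal subgroup of $G$ not containing $G_0$. By Aschbacher's theorem \cite{Asch}, in the form of \cite[Theorem~1.2.1]{KL}, $M$ belongs to one of the geometric families $\cC_1,\dots,\cC_8$ or to the family $\cS$. A geometric $M$ is the normaliser of $M\cap G_0$, and each geometric type gives a single $\PDelta$-class of these intersections \cite[Chapter~4]{KL}.

If $M\in\cS$, then $M$ is almost simple and is the normaliser of its socle $S$. The universal cover of $S$ acts absolutely irreducibly on $V$, and the representation cannot be realised over a proper subfield of $\F$. If $G_0$ is linear or unitary, then the representation is not self-dual. The $\PDelta$-class of $S$ is determined by the module $\bar V$, taken up to automorphisms of $S$ \cite[Corollary~2.10.4]{KL}.

Each $\PDelta$-class splits into at most $\sigma$ classes under $G_0$. We count classes family by family, as in \cite{GLT,Hasa}, and divide $\cS$ according to the socle:
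\begin{itemize}
\item[$\cS_1$] $S=\alt(d)$ with $d\ge8$;
\item[$\cS_2$] $S$ is sporadic, the Tits group, or $\alt(d)$ with $d\le7$;
\item[$\cS_3$] $S$ is of Lie type in characteristic different from $p$;
\item[$\cS_4$] $S$ is of Lie type in characteristic $p$.
\end{itemize}
A group that fits several descriptions is placed in the first of them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Subfield family.} By \cite[Section~4.5]{KL}, the family $\cC_5$ has at most one type for each prime $s$ dividing $f$, and at most three further types. Let $q=q_0^s$ with $s$ an odd prime. The corresponding type forms a single $G_0$-class if $G_0$ is symplectic or orthogonal. If $G_0=\PSL_n^\delta(q)$, it forms
\[
\gcd\Bigl(n,\frac{q-\delta}{q_0-\delta}\Bigr)
\]
classes.

Suppose that a prime $\pi$ divides this number. Then $\pi$ divides $1+y+\dots+y^{s-1}$, where $y=\delta q_0$. So either $\pi=s$, or $y$ has order $s$ modulo $\pi$. In both cases $s$ divides $n\phi(n)$, where $\phi$ is Euler's function. The even number $n\phi(n)$ has at most $2\log_2n$ prime divisors. Hence $\cC_5$ contributes at most
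\[
\omega(f)+\sigma(2\log_2n+3)
\]
classes.

\textbf{Other geometric families.} By \cite[Tables~3.5.A--F]{KL}, there are $O(n)$ types in $\cC_1$, and these do not split under $G_0$ in the linear and unitary cases. The other families, apart from $\cC_5$, have $O(n^\eps)$ types. Including $\cC_5$, the geometric subgroups therefore contribute $\omega(f)+O(n^{1+\eps})$ in (a), and $\omega(f)+O(n)$ in (b).

For (c), the number of types outside $\cC_5$ is at most $\frac32n+4d(n)+\omega(n)+3\log_2n+8\le11n$, where $d(n)$ is the number of divisors of $n$ \cite[Lemma~2.1]{GKS}. So all geometric subgroups together contribute at most $\omega(f)+12\sigma n\le\omega(f)+4\sigma n^{3/2}$.

\medskip
In the remaining cases we count $\PDelta$-classes.

\textbf{Case $\cS_1$.} Let $\Pi(y)$ be the number of partitions of size at most $y$. For $0<z<1$ we have $\Pi(y)\le z^{-y}\prod_{i\ge1}(1-z^i)^{-1}$. Hence $\Pi(y)\ll2^{\eps y}$, and the choice $z=2^{-1/2}$ gives $\Pi(y)\le27\cdot2^{y/2}$.

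Suppose that $\bar V$ is a module for $\alt(d)$ itself. Then it is a constituent of some $D^\mu$ of dimension at most $2n$, and $\mu$ determines it up to automorphisms. By (A2), either $d\le14$, or $d<2\sqrt n+5$, or $d\in\{n+1,n+2\}$. This allows at most $\frac52\sqrt n$ values of $d\ge8$. By (A1), each of them allows at most $\Pi(2\log_22n)$ partitions $\mu$.

Otherwise $\bar V$ is faithful for the double cover, and $d\le2\log_2n+4$ by (A3). In Schur's classification, each partition of $d$ labels at most two faithful ordinary irreducible characters. The number of faithful irreducible Brauer characters is no larger.

The total is at most
\[
\tfrac52\sqrt n\;\Pi(2\log_22n)+2\,\Pi(2\log_2n+4).
\]
This is $O(n^{1/2+\eps})$, and it is at most $135n^{3/2}+216n\le195n^{3/2}$.

\textbf{Case $\cS_2$.} There are $30$ groups, and each universal cover has fewer than $300$ conjugacy classes \cite{Atlas}. This gives at most $9000\le193n^{3/2}$ classes.

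\textbf{Case $\cS_3$.} By (C1) there are fewer than $15n\le5n^{3/2}$ classes. If $G_0$ is linear or unitary, Theorem~\ref{thm:cross}(b) gives the bound $\frac14n^{2/3}+O(n^{1/2+\eps})$.

\textbf{Case $\cS_4$.} We claim that there are at most
\begin{equation}\label{eq:tsum}
\sum_t\gamma(n^{1/t})
\end{equation}
classes, where $t\ge1$ runs over the integers for which $n$ is a $t$-th power. We also claim that the term $\gamma(n)$ can be replaced by $\gamma^*(n)$ if $G_0$ is linear or unitary. The reduction to twisted tensor products used here is due to Seitz \cite{Seitz}. We prove the form that we need.

Exceptional parts of Schur multipliers in characteristic $p$ are $p$-groups. So $\bar V$ is a module for the simply connected group $H\le\bH$, defined over some field $\F_Q$. Let $\varphi$ be the $p$-Frobenius map of $\bH$, except that for $(\Phi,p)=(C_2,2),(F_4,2),(G_2,3)$ we let $\varphi$ be the special isogeny. Then $H$ is the fixed-point group of $\tau\varphi^e$, for some $e$ and a possibly trivial diagram automorphism $\tau$. Call $L(\lambda)$ \emph{basic} if $\lambda$ is nonzero and restricted and, in the three special cases, supported on the short simple roots.

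By Steinberg's theorem \cite{Steinberg}, the irreducible $H$-modules are, without repetition, the tensor products of basic modules twisted by distinct powers $\varphi^i$ with $0\le i<e$. This has two consequences.
\begin{itemize}
\item[(i)] Automorphisms of $H$, the Frobenius map of $k$, and duality each carry such a product, factor by factor, to another one. Duality does not change the exponents $i$.
\item[(ii)] A basic module $L(\lambda)$ has field of definition $\F_{Q^c}$ as an $H$-module, where $c$ is the length of the $\tau$-orbit of $\lambda$. So the Lie type, $\lambda$ and this field determine $H$.
\end{itemize}

Write $\bar V=W_1\otimes\dots\otimes W_t$ accordingly. Let $\rho_j\colon S\to\PGL(\bar V)$ be the action on the $j$-th factor alone. Let $\mathcal A$ be the group of automorphisms of $\PGL(\bar V)$ generated by inner automorphisms, the Frobenius map and inverse-transpose. Let $F\in\mathcal A$ be the $q$-Frobenius map, composed with inverse-transpose in the unitary case. Its fixed-point group is $\PGL(V)$, or $\mathrm{PGU}(V)$ in the unitary case. Every element of $G$ acts on $G_0$ as an element of $\mathcal A$ that commutes with $F$.

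Let $a\in\mathcal A$ normalise $S$. It carries our tensor decomposition to another $S$-invariant one, which has the same factors up to isomorphism by (i). An element of $\PGL(\bar V)$ matching the two decompositions equivariantly centralises $S$, and so it is trivial by Schur's lemma. Hence $a$ permutes the maps $\rho_j$ by conjugation. This applies to $F$ and to the elements of $M$.

Suppose that $F$ has $h\ge2$ orbits on the factors. For an orbit $O$ put $\rho_O=\prod_{j\in O}\rho_j$, and let
\[
Y=\prod_O\rho_O(S)\cong S^h.
\]
Then $Y$ is normalised by $M$ and fixed pointwise by $F$. If $G_0$ is symplectic or orthogonal, each $W_j$ is self-dual by (i). So $Y$ preserves the product of the invariant bilinear forms, which is the form on $\bar V$ up to a scalar. For $p=2$ it also preserves the associated quadratic form that vanishes on pure tensors, and this is the only $S$-invariant quadratic form with that polarisation. As $Y$ is perfect, we conclude in all cases that $Y\le G_0$. Since $Y$ is not normal in $G$, maximality gives $M=N_G(Y)$. But the almost simple group $M$ has no normal subgroup isomorphic to $S^h$.

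So $F$ permutes the $t$ factors cyclically. Thus $W_1$ has dimension $n^{1/t}$, and $W_1$ and $t$ determine $\bar V$. After applying an automorphism of $S$, we may take $W_1=L(\lambda)$ to be basic.

All the $W_j$ have the same field of definition, say $\F_{p^g}$. Then $\bar V$ is invariant under twisting by both $p^g$ and $p^{uf}$. It is not realisable over a proper subfield of $\F$, so $uf$ divides $g$. The orbit of $W_1$ under $F^u$ has length $g/(uf)$, and also length $t/\gcd(t,u)$. So $t$ determines $g$. By (ii), the triple consisting of $t$, the Lie type and $\lambda$ now determines $S$ and $\bar V$. For $t=1$ we have $\bar V=L(\lambda)$, so both claims follow.

By Lemma~\ref{lem:gamma}, the count in this case is $O(n^{1/2+\eps})$ for linear and unitary groups, and $O(n)$ in general. For $n\ge13$, the sum \eqref{eq:tsum} is also at most
\[
320\bigl(n^{3/2}+(\log_2n-1)n^{3/4}\bigr)\le448\,n^{3/2}.
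\]

\begin{table}[hbt]
\[
\begin{array}{cccc}
\toprule
\text{family}&\text{linear, unitary}&\text{symplectic, orthogonal}&\text{explicit}\\
\midrule
\cS_1&O(n^{1/2+\eps})&O(n)&195n^{3/2}\\
\cS_2&O(1)&O(1)&193n^{3/2}\\
\cS_3&\frac14n^{2/3}+O(n^{1/2+\eps})&O(n)&5n^{3/2}\\
\cS_4&O(n^{1/2+\eps})&O(n)&448n^{3/2}\\
\bottomrule
\end{array}
\]
\caption{Upper bounds for the number of $\PDelta$-classes in $\cS$, for $n\ge13$}\label{tab:final}
\end{table}

\textbf{Conclusion.} The results for $\cS$ are collected in Table~\ref{tab:final}. Multiplying by $\sigma$ and adding the geometric classes proves (a) and (b) for $n\ge13$. It also gives
\[
m(G)\le845\,\sigma n^{3/2}+\omega(f),
\]
which implies (c).

For $n\le12$, including the groups with exceptional graph automorphisms, the tables in \cite{BHR} show that the number of classes other than subfield subgroups is bounded. The computation for $\cC_5$ above then gives $m(G)\le\omega(f)+O(1)$. This completes the proof.
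\end{proof}

\section{The lower bound}\label{sec:sharp}

We use the principal series of $\SU_3(r)$. These modules are imprimitive over $k$, but the congruences on $p$ ensure that no system of imprimitivity gives a geometric subgroup of $\PSL_n^\delta(p)$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $G_0=\PSL_n^\delta(p)$ and $H=\SU_3(r)$. Since $3\nmid r+1$, the group $H$ is simple, with trivial multiplier and outer automorphism group of order $2$. Also $n=(r+1)(r^2-r+1)$ is a product of two coprime factors. The congruences give $p\equiv\delta\pmod n$. Thus $\sigma=n$ and $p\ge r^3$. In particular $p$ divides neither $|H|$ nor $|G_2(r)|$.

\textbf{Construction.} A Borel subgroup $B=UT$ has index $n$ in $H$, and $T$ is cyclic of order $r^2-1$. The Weyl group acts on $T$ by $t\mapsto t^{-r}$, and the outer automorphism acts by $t\mapsto t^r$. There are $(r-1)^2$ characters $\theta\colon T\to k^\times$ with $\theta^{r+1}\ne1$ and $\theta^{r-1}\ne1$. For these, the module $V_\theta=\mathrm{Ind}_B^H\theta$ is irreducible of dimension $n$, and $V_\theta\cong V_{\theta'}$ exactly when $\theta'\in\{\theta,\theta^{-r}\}$.

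The dual of $V_\theta$ and its image under the outer automorphism are both $V_{\theta^{-1}}$, which is not isomorphic to $V_\theta$. So these modules form $(r-1)^2/4$ orbits under automorphisms.

We have $\theta^p=\theta^{-\delta r}$, so the Frobenius twist of $V_\theta$ is $V_{\theta^\delta}$. If $\delta=1$, then $V_\theta$ is realised over $\F_p$. If $\delta=-1$, it is realised over $\F_{p^2}$ and carries an invariant unitary form \cite[Lemma~2.10.15]{KL}. We obtain $(r-1)^2/4$ classes under $\PDelta$ of subgroups $S\cong H$ of $G_0$.

The outer automorphism does not fix $V_\theta$, so $N_{\PDelta}(S)=S$. Each $\PDelta$-class therefore splits into exactly $n$ classes under $G_0$. It remains to show that $S$ is maximal in $G_0$. Let $M$ be a maximal subgroup containing $S$. We shall use that nontrivial projective representations of $H$ in characteristic different from $r$ have degree at least $r^2-r$ \cite{LaSe}, and that proper subgroups of $H$ have index at least $n$ \cite[Table~5.2.A]{KL}.

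\textbf{Geometric overgroups.} Absolute irreducibility of the perfect group $S$ excludes $\cC_1$ and $\cC_3$. The families $\cC_4$ and $\cC_7$ would give a nontrivial projective representation of degree at most $\sqrt n$, which is impossible. The family $\cC_6$ requires $n$ to be a prime power. As $q=p$ is prime, members of $\cC_5$ and $\cC_8$ preserve a nondegenerate bilinear form, whereas $V_\theta$ is not self-dual.

Suppose that $M\in\cC_2$. Then $H$ permutes the summands transitively, and the stabiliser of a summand has index dividing $n$. It therefore contains a Sylow $r$-subgroup and is conjugate to $B$. So $B$ stabilises a summand of dimension one. This line is defined over $\F_p$ if $\delta=1$, and is nondegenerate over $\F_{p^2}$ if $\delta=-1$. In both cases the character $\theta'$ of $B$ on the line satisfies $(\theta')^{p-\delta}=1$. By Frobenius reciprocity, $\theta'\in\{\theta,\theta^{-r}\}$. Hence $(\theta')^{p-\delta}=(\theta')^{-\delta(r+1)}\ne1$, a contradiction.

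\textbf{Almost simple overgroups.} So $M\in\cS$. Its socle $X$ contains $S$, since outer automorphism groups of simple groups are soluble. For large $r$, the group $X$ is not sporadic. If $X=\alt(d)$, then $d\ge n$. By (A2) and (A3) the module would be $D^{(d-1,1)}$, which is self-dual. Thus $X$ is of Lie type, say of rank $l$ and characteristic $c$.

Suppose that $c\ne r$. The group $X$ has a nontrivial projective representation of degree at most $\max(248,2l+1)$ in characteristic $c$. So $X$ is classical and $2l+1\ge r^2-r$. If $c\ne p$, then (C3) gives $n\gg2^l$, which is false for large $r$. If $c=p$, then $n<l^2/2$. By \eqref{eq:quad} and Steinberg's theorem, the module is a twist of a natural module. It is not self-dual, so $X$ is linear or unitary of dimension $n$. The conditions on fields and forms in the definition of $\cS$ then force $X=G_0$, a contradiction.

Hence $c=r$. By the bounds of \cite{LaSe}, the group $X$ is one of
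\[
\PSL_2(r^e),\quad\PSL_3^\pm(r),\quad\PSL_4^\pm(r),\quad\PSp_4(r),\quad\PSp_6(r),\quad G_2(r).
\]
It has nonabelian Sylow $r$-subgroups and order divisible by $r^2-r+1$. This leaves $\PSU_3(r)$, $\PSU_4(r)$, $\PSp_6(r)$ and $G_2(r)$. Every irreducible Brauer character of $\SU_4(r)$ or $\mathrm{Sp}_6(r)$ has degree less than $r^3$ or degree $\gg r^4$; see \cite{HM} and \cite[Section~3]{Hasa}. So degree $n$ does not occur for these groups. The group $G_2(r)$ has exactly one irreducible character of degree $r^3+1$ \cite{CR}, and this character is therefore self-dual.

We conclude that $X=S$, and so $M=N_{G_0}(S)=S$. Thus $m(G_0)\ge\frac14n(r-1)^2$. The last inequality of the theorem follows from $r\le n^{1/3}$ and $n^{2/3}\le r^2+1$.
\end{proof}

\end{document}
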